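# Tverberg numbers of discrete sets in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $S\subset\mathbb R^d$ be a discrete set with Helly number $h$, and let $q$ be a prime power. We prove that any $hq-\lceil h/d\rceil+1$ points of $S$ can be split into $q$ parts whose convex hulls share a point of $S$. This bound is attained for infinitely many pairs $(d,h)$. It follows that the $m$-th Tverberg number of $S$ is $(1+o(1))hm$ as $m\to\infty$, uniformly in $S$ and $d$. This removes a factor $d$ from the best previous bound. In particular, the Radon number of $\mathbb Z^d$ is $\Theta(2^d)$, and that of $\mathbb Z^3$ is at most 14.

## 1. Introduction

A set $S\subset\mathbb R^d$ is *discrete* if its bounded subsets are finite. Its *Helly number* $\mathrm H(S)$ is the least $h$ such that a finite family of convex sets has a common point in $S$ whenever every subfamily with at most $h$ members does. For $m\ge2$, the *Tverberg number* $\mathrm{Tv}(S,m)$ is the least $n$ such that every multiset of $n$ points of $S$ has a partition $A_1,\dots,A_m$ with
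$$S\cap\operatorname{conv}A_1\cap\dots\cap\operatorname{conv}A_m\ne\varnothing .$$
We call this an *$S$-Tverberg partition*. The number $\mathrm{Tv}(S,2)$ is the *Radon number* of $S$.

### Previous results

Let $S$ be discrete with $h=\mathrm H(S)<\infty$. The main theorem of De Loera, Hogan, Meunier and Mustafa [5] states that
$$\mathrm{Tv}(S,m)=h(m-1)+1\qquad\text{if } d=2 \text{ and } m\ge3. \tag{1}$$
In higher dimensions the known bounds differ by a factor of about $d$:
$$h(m-1)+1\le \mathrm{Tv}(S,m)\le dh(m-1)+1. \tag{2}$$
The upper bound is due to De Loera, La Haye, Rolnick and Soberón [6].

For $S=\mathbb Z^d$ we have $h=2^d$ by Doignon's theorem [8]. Here (2) has been improved in special cases:

- $5\cdot2^{d-2}+1\le\mathrm{Tv}(\mathbb Z^d,2)\le d(2^d-1)+3$ for $d\geq 3$ (Doignon, Onn, Sierksma; see [4, 14]);
- $\mathrm{Tv}(\mathbb Z^3,2)\le17$ (Bezdek and Blokhuis [3]);
- $\mathrm{Tv}(\mathbb Z^3,m)\le24m-31$ [5].

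To my knowledge these are the best bounds to date. See [4, 18] for accounts from 2026.

### New results

**Theorem 1.** *Let $S\subset\mathbb R^d$ be a nonempty discrete set with $h=\mathrm H(S)<\infty$. For every prime power $q$,*
$$\mathrm{Tv}(S,q)\le hq-\lceil h/d\rceil+1 .$$

This exceeds the lower bound in (2) by less than $h$, however large $q$ is.

Let $\widehat m$ be the least prime power that is at least $m$. Merging parts gives $\mathrm{Tv}(S,m)\le\mathrm{Tv}(S,\widehat m)$. We have $\widehat m\le 6m/5$, by Nagura's theorem [13] for $m\ge25$ and by inspection for smaller $m$. Also $\widehat m=m+O(m^{0.525})$ by [2]. So Theorem 1 has the following consequence.

**Corollary 2.** *For $S$ as in Theorem 1 and every $m\ge2$,*
$$h(m-1)+1\le\mathrm{Tv}(S,m)\le h\widehat m-\lceil h/d\rceil+1\le\tfrac65hm .$$
*In particular $\mathrm{Tv}(S,m)=hm\,\bigl(1+O(m^{-0.475})\bigr)$, with an absolute implied constant.*

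Thus (1) holds asymptotically in every dimension. The corollary improves all the upper bounds listed above, for every $d\ge3$ and every $m\ge2$.

| Quantity | Known lower bound | Previous upper bound | New upper bound |
|---|---|---|---|
| $\mathrm{Tv}(\mathbb Z^d,m)$ | $2^d(m-1)+1$ | $d2^d(m-1)+1$ | $2^d\widehat m-\lceil 2^d/d\rceil+1$ |
| $\mathrm{Tv}(\mathbb Z^d,2)$ | $5\cdot2^{d-2}+1$ | $d(2^d-1)+3$ | $2^{d+1}-\lceil 2^d/d\rceil+1$ |
| $\mathrm{Tv}(\mathbb Z^3,m)$ | $8m-7$ | $24m-31$ | $8\widehat m-2$ |
| $\mathrm{Tv}(\mathbb Z^3,2)$ | $11$ | $17$ | $14$ |
| $\mathrm{Tv}(\mathbb Z^d\times\mathbb R^k,m)$ | $2^d(t-1)+1$ | $d2^d(t-1)+1$ | $2^d\,\widehat t-\lceil 2^d/d\rceil+1$ |

In the last row $t=(m-1)(k+1)+1$. The earlier bounds in that row are from [5]. The new one uses the inequality $\mathrm{Tv}(\mathbb Z^d\times\mathbb R^k,m)\le\mathrm{Tv}(\mathbb Z^d,t)$ of [5, Theorem 3].

The next theorem shows that the exact formula (1) fails already in dimension three, and that Theorem 1 is sharp.

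**Theorem 3.**

(a) *There is a seven-point set $S\subset\mathbb R^3$ with $\mathrm H(S)=5$ and $\mathrm{Tv}(S,m)\ge5(m-1)+2$ for all $m\ge2$.*

(b) *Let $p\ge7$ be prime and $r\ge1$. Put $d=p^2+p+1$ and $h=2r(p^2-1)$. There is a finite set $S\subset\mathbb R^d$ with $\mathrm H(S)=h$ and*
$$\mathrm{Tv}(S,m)\ge hm-2r+1\qquad\text{for all } m\ge p^2-1 .$$

If $2r\le p-1$ in (b), then $\lceil h/d\rceil=2r$. In that case Theorem 1 holds with equality for every prime power $q\ge p^2-1$. For arbitrary $r$ we have $2r=(1+O(d^{-1/2}))h/d$. So the term $h/d$ is asymptotically best possible as $d\to\infty$, even when $h$ is much larger than $d$.

The exact values of $\mathrm{Tv}(\mathbb Z^d,m)$ for $d\ge3$ remain open. I also do not know whether Theorem 1 holds when $q$ is not a prime power.

### Method

The proof of (2) fixes a point of large halfspace depth and then packs simplices around it, which costs the factor $d$. We instead map a simplex continuously to the complex of empty convex polytopes of $S$. This complex has dimension at most $h-1$, and it is contractible by a theorem of Edelman and Reiner [9]. The Tverberg theorem for maps to polyhedra (Volovikov; see Karasev [12, §5]) would then give the bound $hq$. To get the sharp bound we also estimate the local homology of the complex.

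## 2. Free sets

For finite $B\subset S$, put $\operatorname{cl}B=S\cap\operatorname{conv}B$. This is a finite set. Call $B$ *closed* if $\operatorname{cl}B=B$, and *free* if all its subsets are closed. Equivalently, $B$ is free if it is closed and each of its points is a vertex of $\operatorname{conv}B$.

We use the following theorem of Hoffman [10] (see also [1]):

> For discrete $S$, the Helly number $\mathrm H(S)$ is the supremum of the sizes of the free sets.

Taking $m-1$ copies of a largest free set gives the lower bound in (2).

Fix a nonempty finite closed set $P\subset S$. Let $K$ be the simplicial complex of free subsets of $P$. Its faces have at most $h$ elements. We write $K[C]$ for the subcomplex induced on $C\subset P$.

Call a simplicial complex $X$ of subsets of $P$ *saturated* if $B\in X$ implies $\operatorname{cl}B\in X$. The last assertion of the next lemma is due to Edelman and Reiner [9].

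**Lemma 4.** *Every saturated complex $X$ deformation retracts onto $X\cap K$. In particular, $K[C]$ is contractible for every nonempty closed $C\subset P$.*

*Proof.* Suppose $X$ has a face that is not free, and let $C$ be a largest such face. Supersets of $C$ are not free, so $C$ is a maximal face of $X$. By saturation, $C$ is closed. Let $V$ be the vertex set of $\operatorname{conv}C$. Since $C$ is not free, $\varnothing\ne V\subsetneq C$.

If $B\in X$ contains $V$, then $\operatorname{cl}B$ is a face containing $C$, so $\operatorname{cl}B=C$. Hence $C$ is the only maximal face containing $V$, and deleting all $B$ with $V\subset B\subset C$ is a collapse.

The deleted faces are exactly those with closure $C$. So none of them is free, and the remaining complex is saturated. Repeating this step collapses $X$ onto $X\cap K$.

For the last assertion, take $X$ to be the full simplex on $C$. ∎

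If $S$ affinely spans $\mathbb R^d$, then $h\ge d+1$, as the facets of a simplex with vertices in $S$ show. We treat the case of equality separately. For $d=2$ this case is in [5].

**Lemma 5.** *If $S$ affinely spans $\mathbb R^d$ and $h=d+1$, then $\mathrm{Tv}(S,m)=h(m-1)+1$ for all $m\geq 2$.*

*Proof.* Let $Z\subset S$ be a minimal affinely dependent set. Let $Z_+$ and $Z_-$ be the positive and negative supports of its affine dependence $\mu$. We first show that
$$S\cap\operatorname{conv}Z_+\cap\operatorname{conv}Z_-\ne\varnothing. \tag{3}$$

Extend $Z$ to an affinely spanning set $Y\subset S$ of size $d+2$. Up to scale, $\mu$ is the only affine dependence of $Y$. Any $d+1$ of the sets $\operatorname{conv}(Y\setminus\{y\})$, $y\in Y$, share a point of $Y$. Since $h=d+1$, all of them share a point $s\in S$.

The representations of $s$ as a convex combination of $Y$ form a segment $\{\lambda+t\mu:t_0\le t\le t_1\}$. Every coordinate vanishes somewhere on this segment. The coordinates outside $Z$ are constant, so they vanish throughout. Those in $Z_+$ are increasing, so they vanish at $t_0$. Those in $Z_-$ vanish at $t_1$. This proves (3).

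Now fix $x\in\operatorname{conv}S$, and let $F$ be an inclusion-minimal closed set with $x\in\operatorname{conv}F$.

*The set $F$ is free.* Suppose $c\in F$ is not a vertex of $\operatorname{conv}F$. Then $x$ lies on a segment from $c$ to a proper face of $\operatorname{conv}F$. That face misses some vertex $v$. So the closed set $F\setminus\{v\}$ contradicts minimality.

*The set $F$ is unique.* Suppose $F'\ne F$ is another such set. By freeness and minimality, $x$ is a convex combination with all coefficients positive of $F$, and also of $F'$. Subtracting gives a nonzero affine dependence with positive support in $F$ and negative support in $F'$.

Every affine dependence is a sum of minimally supported dependences whose signs agree with it. So there is a minimal dependent set $Z$ with $Z_+\subset F$ and $Z_-\subset F'$. The sets $Z_+$ and $Z_-$ are closed and disjoint, which contradicts (3).

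By uniqueness, $F\subset\operatorname{cl}B$ for every finite $B\subset S$ with $x\in\operatorname{conv}B$. Hence every ordinary Tverberg partition of points of $S$ is an $S$-Tverberg partition. Tverberg's theorem [15] provides such a partition for any $(d+1)(m-1)+1$ points. ∎

## 3. The homology of the deleted join

Throughout this section, $d\ge2$ and $h\ge d+2$. Homology has coefficients in a fixed field.

A complex is *$L$-Leray* if every induced subcomplex has $\widetilde H_i=0$ for all $i\ge L$. We need two known facts.

- **(Wegner [17])** The nerve of a finite family of convex sets in $\mathbb R^L$ is $L$-Leray.
- **(Kalai and Meshulam [11])** If $X_1,\dots,X_g$ are complexes on the same vertex set and $X_i$ is $L_i$-Leray, then $\bigcup_i X_i$ is $(L_1+\dots+L_g+g-1)$-Leray.

We use the second fact only with all $L_i\ge1$. It then does not matter whether every element of the ground set is a vertex of every $X_i$, because adding isolated vertices does not affect homology in positive degrees.

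Let $\mathcal C(X)$ be the augmented chain complex of $X$, graded so that **a face with $j$ elements has degree $j$**. With $*$ denoting the join,
$$H_j(\mathcal C(X))=\widetilde H_{j-1}(X),\qquad \mathcal C(X*Y)=\mathcal C(X)\otimes \mathcal C(Y).$$
By Lemma 4, $\mathcal C(K)$ is acyclic.

For a nonempty face $G\in K$, define
$$T_G=\mathcal C(K)\big/\mathcal C(\{F\in K:G\not\subset F\}).$$
The faces containing $G$ form a basis of $T_G$. Put
$$t_1=d+1,\qquad t_g=\min(h,gd)\quad\text{for } g\ge2.$$

**Lemma 6.** *If $G\in K$ and $|G|=g\ge1$, then $H_j(T_G)=0$ for all $j>t_g$.*

*Proof.* The complex $T_G$ is zero in degrees above $h$. It remains to prove vanishing above $d+1$ when $g=1$, and above $gd$ when $g\ge2$.

The complex
$$X_G=\{B\subset P:G\not\subset\operatorname{conv}B\}$$
is saturated, and $X_G\cap K=\{F\in K:G\not\subset F\}$. By Lemma 4 and the acyclicity of $\mathcal C(K)$,
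$$H_j(T_G)\cong\widetilde H_{j-2}(X_G). \tag{4}$$

Suppose $G=\{x\}$. By strict separation, $X_G$ is the nerve of the convex sets $\{u\in\mathbb R^d:\langle u,b-x\rangle<0\}$, $b\in P$. So $X_G$ is $d$-Leray, and (4) vanishes for $j>d+1$.

Suppose $g\ge2$. For each $x\in G$ choose $x'\in G\setminus\{x\}$, and set
$$N_x=\{u:\langle u,x-x'\rangle=1,\ \langle u,x-y\rangle>0\text{ for all }y\in G\setminus\{x\}\}.$$
This convex set lies in an affine hyperplane. It is nonempty because $x$ is a vertex of $\operatorname{conv}G$. Let $Y_x$ be the nerve of the convex sets
$$\{u\in N_x:\langle u,b-x\rangle<0\},\qquad b\in P.$$
Then $Y_x$ is $(d-1)$-Leray.

We claim that $X_G=\bigcup_{x\in G}Y_x$. If $B\in Y_x$, then $x\notin\operatorname{conv}B$, so $B\in X_G$. Conversely, let $\varnothing\ne B\in X_G$. By separation, some $u$ satisfies
$$\max_{b\in B}\langle u,b\rangle<\max_{y\in G}\langle u,y\rangle .$$
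After a small perturbation of $u$, the maximum on the right is attained at a unique $x\in G$. A positive multiple of $u$ then lies in $N_x$, so $B\in Y_x$.

Hence $X_G$ is $L$-Leray with $L=g(d-1)+g-1=gd-1$. So (4) vanishes for $j>gd$. ∎

Let $q\ge2$. The faces of the $q$-fold join $K^{*q}$ are the tuples $(F_1,\dots,F_q)$ of possibly empty faces of $K$. Define the subcomplex
$$D=\{(F_1,\dots,F_q)\in K^{*q}:F_1\cap\dots\cap F_q=\varnothing\}.$$

**Lemma 7.** *Let $n=hq-\lceil h/d\rceil+1$. Then $\widetilde H_i(D)=0$ for all $i\ge n-1$.*

*Proof.* We first check that
$$qt_g-g+1\le n\qquad\text{for all } g\ge1. \tag{5}$$
With $g_0=\lceil h/d\rceil$, this says $q(h-t_g)\ge g_0-g$.

- If $g\ge g_0$, it holds because $t_g\le h$.
- If $2\le g<g_0$, then $h-t_g=h-gd\ge(g_0-1-g)d+1\ge g_0-g$.
- If $g=1$, then $g_0-1\le h-d\le2(h-d-1)\le q(h-t_1)$, since $h\ge d+2$.

Now set
$$Q=\mathcal C(K)^{\otimes q}/\mathcal C(D),\qquad M_g=\bigoplus_{G\in K,\ |G|=g}T_G^{\otimes q}.$$
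A basis of $Q$ consists of the tuples with $\bigcap_i F_i\ne\varnothing$. A basis of $T_G^{\otimes q}$ consists of the tuples with $G\subset\bigcap_i F_i$. So there are quotient chain maps $Q\to T_G^{\otimes q}\to T_{G'}^{\otimes q}$ whenever $\varnothing\ne G\subset G'$.

Order $P$, and combine these maps with the usual simplicial coboundary signs. We obtain a sequence of chain complexes
$$0\to Q\to M_1\to M_2\to\dots\to M_h\to0 .$$
This sequence is exact. Indeed, as a sequence of vector spaces it is a direct sum over the tuples with nonempty intersection. The summand of a tuple is the augmented cochain complex of the full simplex on $\bigcap_i F_i$, which is exact.

Let $Z_g=\ker(M_g\to M_{g+1})$, so that $Z_1\cong Q$ and $Z_{h+1}=0$. We have short exact sequences
$$0\to Z_g\to M_g\to Z_{g+1}\to0 .$$
Fix $j>n$. By (5), $j+g-1>qt_g$. So $H_{j+g-1}(M_g)=0$ by Lemma 6 and the Künneth formula. Hence each connecting map
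$$H_{j+g}(Z_{g+1})\to H_{j+g-1}(Z_g)$$
is surjective. Composing these maps for $g=h,\dots,1$ gives $H_j(Q)=0$.

Finally, $\mathcal C(K)^{\otimes q}$ is acyclic, so $H_j(Q)\cong\widetilde H_{j-2}(D)$. The lemma follows. ∎

## 4. Proof of Theorem 1

We need a known Borsuk–Ulam theorem, which follows from Volovikov's index theory [16]. We include a short derivation from Borel's localization theorem.

**Lemma 8.** *Let $p$ be prime, and let $\Gamma=(\mathbb Z/p)^a$ act simplicially on finite complexes $E$ and $D$. Suppose that, over $\mathbb F_p$ and for some $s\ge1$,*
$$\widetilde H_i(E)=0\ \text{ for } i<s,\qquad \widetilde H_i(D)=0\ \text{ for } i\ge s.$$
*If there is a continuous equivariant map $E\to D$, then $\Gamma$ fixes a point of $D$.*

*Proof.* Extend the map to the cones, $cE\to cD$, and consider the induced map of singular cochain complexes
$$U=C^*(cD,D)\longrightarrow V=C^*(cE,E).$$
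The cohomology of $U$ lies in degrees at most $s$, and that of $V$ lies in degrees at least $s+1$. So the canonical truncation maps $\tau_{\le s}U\to U$ and $V\to\tau_{\ge s+1}V$ are quasi-isomorphisms of complexes of $\mathbb F_p\Gamma$-modules.

The composite $\tau_{\le s}U\to\tau_{\ge s+1}V$ is zero for degree reasons. Taking group hypercohomology shows that $H^*_\Gamma(cD,D)\to H^*_\Gamma(cE,E)$ is zero.

Since $H^*_\Gamma(cD)\to H^*_\Gamma(cE)$ is an isomorphism, the map $H^*_\Gamma(cD,D)\to H^*_\Gamma(cD)$ is also zero. Therefore
$$H^*(B\Gamma)=H^*_\Gamma(cD)\to H^*_\Gamma(D)$$
is injective. For an elementary abelian $p$-group acting on a finite complex, this injectivity implies the existence of a fixed point, by the localization theorem [7, Ch. III, §3]. ∎

*Proof of Theorem 1.* The case $|S|=1$ is trivial. Passing to the affine hull of $S$ can only decrease the claimed bound, so assume that $S$ affinely spans $\mathbb R^d$. If $h=d+1$, apply Lemma 5. Otherwise $h\ge d+2$. Then $d\ge2$, because subsets of a line have Helly number at most 2.

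Let $q=p^a$ and $n=hq-\lceil h/d\rceil+1$. Suppose that $x_1,\dots,x_n\in S$, not necessarily distinct, have no $S$-Tverberg partition into $q$ parts. For $I\subset[n]$, put
$$P_I=\operatorname{cl}\{x_i:i\in I\}.$$
Take $P=P_{[n]}$, and define $K$ and $D$ as above.

Let $\Delta$ be the simplex with vertex set $[n]$, with faces $\Delta_I$. There is a continuous map $f:\Delta\to K$ such that
$$f(\Delta_I)\subset K[P_I]\qquad\text{for all nonempty } I\subset[n]. \tag{6}$$
To construct it, send vertex $i$ to $x_i$ and proceed by induction on $|I|$. The boundary of $\Delta_I$ is already mapped into $K[P_I]$, which is contractible by Lemma 4. So the map extends over $\Delta_I$.

Let $E\subset\Delta^{*q}$ be the complex of tuples $(I_1,\dots,I_q)$ of pairwise disjoint subsets of $[n]$. It is the $n$-fold join of a set of $q$ points. Hence $\widetilde H_i(E)=0$ for $i<n-1$.

We claim that the join map $f^{*q}:\Delta^{*q}\to K^{*q}$ sends $E$ into $D$. By (6), a point of the face $(I_1,\dots,I_q)$ is sent into a face $(F_1,\dots,F_q)$ with $F_j\subset P_{I_j}$ for all $j$. A point of $\bigcap_j F_j$ would be a point of $S$ lying in every $\operatorname{conv}\{x_i:i\in I_j\}$. Adding the unused indices to $I_1$ would then give an $S$-Tverberg partition. So $\bigcap_j F_j=\varnothing$, as claimed.

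Identify the $q$ join factors with the elements of $\Gamma=(\mathbb Z/p)^a$, and let $\Gamma$ permute them by translation. The map $E\to D$ is equivariant. By Lemma 7, and Lemma 8 with $s=n-1$, the group $\Gamma$ fixes a point of $D$.

The smallest face containing this point is invariant. Since $\Gamma$ is transitive on the factors, this face has the form $(F,\dots,F)$ with $F\ne\varnothing$. No such face belongs to $D$, a contradiction. ∎

## 5. Proof of Theorem 3

We use a simple observation. If a vertex of $\operatorname{conv}S$ lies in the convex hull of every part of a partition into $m$ parts, then it occurs at least $m$ times in the multiset.

### Part (a)

Let $e_1,e_2,e_3$ be the standard basis of $\mathbb R^3$, and put $b_i=e_i-(1,1,1)$. These six points are the vertices of a triangular prism. Let $S$ consist of them and the origin.

In any convex representation $0=\sum\alpha_ie_i+\sum\beta_ib_i$, we have
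$$\alpha_i+\beta_i=\beta_1+\beta_2+\beta_3=\tfrac13\qquad(i=1,2,3).$$
So $\sum\alpha_i=2/3$ and each $\alpha_i\le1/3$. Hence every such representation uses at least two of the $e_i$. It follows that $\{0,e_1,b_1,b_2,b_3\}$ is free.

The origin is the centroid of $b_i,e_j,e_k$ whenever $\{i,j,k\}=\{1,2,3\}$. So any five vertices of the prism have the origin in their convex hull, and a free set contains at most four of them. Thus $\mathrm H(S)=5$.

Take $m-1$ copies of each of $b_1,b_2,b_3,e_1,e_2$, and one copy of $e_3$. No vertex occurs $m$ times. The $e_i$ occur only $2m-1$ times in total, so the origin cannot lie in the convex hulls of $m$ disjoint parts. Hence these $5(m-1)+1$ points have no $S$-Tverberg partition into $m$ parts. ∎

### Part (b)

Put $k=p^2-1$. We first build a set $S_0$ in dimension $p^2+p-1$.

**The polytope.** Let $\Pi=\mathbb F_p^2$, and let $\Lambda$ be the set of the $p^2$ nonvertical lines. Divide $\Pi$ into $p$ *blocks* according to the first coordinate, and divide $\Lambda$ into $p$ blocks according to slope.

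Each line contains exactly one point of each block of $\Pi$. Each point lies on exactly one line of each block of $\Lambda$. Exchanging the point $(a,b)$ with the line $y=ax-b$ preserves incidence and blocks, so $\Pi$ and $\Lambda$ play symmetric roles.

For $\gamma\in\mathbb R^\Pi$ and $\ell\in\Lambda$, write $\gamma(\ell)=\sum_{z\in\ell}\gamma(z)$. Define $R:\mathbb R^\Pi\to\mathbb R^\Lambda$ by
$$(R\gamma)(\ell)=\gamma(\ell)/\sqrt p .$$
Let $U\subset\mathbb R^\Pi$ and $U'\subset\mathbb R^\Lambda$ be the spaces of functions with sum zero on every block. Both have dimension $p(p-1)$, and $RU\subset U'$.

Two points in different blocks lie on exactly one line of $\Lambda$, and two distinct points of the same block lie on none. So $R^{\mathsf T}R\gamma=\gamma$ for $\gamma\in U$. Therefore the subspace
$$V=\{(\gamma,-R\gamma):\gamma\in U\}=\{(-R^{\mathsf T}\delta,\delta):\delta\in U'\}$$
of $\mathbb R^\Pi\oplus\mathbb R^\Lambda$ is symmetric in $\Pi$ and $\Lambda$.

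Let $\pi$ be the quotient map by $V$, and let $\Sigma$ be the standard simplex in $\mathbb R^\Pi\oplus\mathbb R^\Lambda$. The polytope $\pi(\Sigma)$ has dimension
$$2p^2-1-p(p-1)=p^2+p-1 .$$

Suppose $z\in\Pi$, $\gamma\in U$ and $e_z+(\gamma,-R\gamma)\ge0$. Then $-R\gamma$ is nonnegative with sum zero, so $R\gamma=0$ and $\gamma=0$. Thus $e_z$ is the only point of $\Sigma$ in its fibre under $\pi$. By symmetry the same holds for $e_\ell$, $\ell\in\Lambda$.

So the $2p^2$ basis vectors map to distinct vertices of $\pi(\Sigma)$. We identify this vertex set with $W=\Pi\sqcup\Lambda$.

**Two more points.** Let $o_1$ be the image under $\pi$ of the point of $\Sigma$ proportional to
$$\Bigl(\tfrac1p\mathbf 1_\Pi,\ \tfrac{p-3}{\sqrt p}\mathbf 1_\Lambda\Bigr).$$
Define $o_2$ in the same way with $\Pi$ and $\Lambda$ exchanged. Put $S_0=W\cup\{o_1,o_2\}$.

Add $(\gamma,-R\gamma)\in V$ to the displayed vector, and write $\beta=\frac1p\mathbf 1_\Pi+\gamma$. The coordinate at $\ell\in\Lambda$ becomes $(p-2-\beta(\ell))/\sqrt p$. So the representations of $o_1$ as a convex combination of $W$ correspond to the functions $\beta:\Pi\to\mathbb R_{\ge0}$ such that
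$$\beta\text{ has sum 1 on every block},\qquad \beta(\ell)\le p-2\ \text{ for all }\ell\in\Lambda. \tag{7}$$
The coefficient of $z\in\Pi$ vanishes exactly when $\beta(z)=0$. The coefficient of $\ell\in\Lambda$ vanishes exactly when $\beta(\ell)=p-2$.

Distinct lines $\ell,\ell'$ share at most one point. Hence every $\beta\ge0$ with block sums 1 satisfies
$$\beta(\ell)+\beta(\ell')\le p+1<2(p-2). \tag{8}$$
So at most one line has coefficient zero in a representation of $o_1$. With symmetry, this gives the first property we need.

> **(i)** If $B\subset W$ and $o_1\in\operatorname{conv}B$, then $|B\cap\Lambda|\ge k$. If $o_2\in\operatorname{conv}B$, then $|B\cap\Pi|\ge k$.

In particular $o_1,o_2\notin W$. The second property is the following.

> **(ii)** If $Z\subset W$ and $|Z|\le3$, then $\operatorname{conv}(W\setminus Z)$ contains $o_1$ or $o_2$.

To prove (ii), we may assume by symmetry that $|Z\cap\Lambda|\le1$. Let $\beta_0$ spread mass 1 uniformly over the points outside $Z$ in each block. Then
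$$\beta_0(\ell)\le \frac p{p-3}<p-2\qquad\text{for all }\ell\in\Lambda .$$
If $Z$ contains no line, $\beta_0$ gives a representation of $o_1$ that avoids $Z$.

Otherwise $Z$ consists of one line $\ell$ and at most two points. In each block whose point on $\ell$ is not in $Z$, move all the mass of $\beta_0$ to that point. The resulting function $\beta_1$ has $\beta_1(\ell)\ge p-2$.

Some convex combination $\beta$ of $\beta_0$ and $\beta_1$ therefore has $\beta(\ell)=p-2$. It vanishes on $Z\cap\Pi$, and it satisfies (7) by (8). So it gives a representation of $o_1$ that avoids $Z$. This proves (ii).

By (ii), a free subset of $S_0$ contains at most $2p^2-4$ elements of $W$. So it has at most $2p^2-2=2k$ elements in all.

**The set $S$.** Let $C\subset\mathbb R^2$ be a set of $r$ points in convex position. Identify the affine hull of $S_0$ with $\mathbb R^{p^2+p-1}$, and put
$$S=S_0\times C\subset\mathbb R^{p^2+p+1}.$$
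Each fibre $S_0\times\{c\}$ is the intersection of $S$ with a face of $\operatorname{conv}S$. So a point of a fibre lies in the convex hull of $B\subset S$ only if it lies in the convex hull of the part of $B$ in that fibre. A free set meets each fibre in a free set, so $\mathrm H(S)\le2kr=h$.

Let $m\ge k$. In each fibre choose a multiset of $km-1$ points from $\Pi$ and $km-1$ points from $\Lambda$, with all multiplicities at most $m-1$. This is possible because $(k+1)(m-1)\ge km-1$.

Consider a partition of the resulting multiset into $m$ parts. No vertex of $\operatorname{conv}S$ lies in all the convex hulls, because no point occurs $m$ times. By (i), a common point $(o_1,c)$ would require $km$ points from $\Lambda\times\{c\}$. A common point $(o_2,c)$ would require $km$ points from $\Pi\times\{c\}$. So the partition is not an $S$-Tverberg partition, and
$$\mathrm{Tv}(S,m)\ge2r(km-1)+1=hm-2r+1 .$$

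Finally, Theorem 1 gives $\mathrm H(S)\,q\ge hq-2r+1$ for all large prime powers $q$. Hence $\mathrm H(S)=h$. ∎
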